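\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand\la{\lambda}
\newcommand\las{\lambda_\star}
\newcommand\eps{\varepsilon}
\newcommand\E{\mathbb E}
\renewcommand\Pr{\mathbb P}
\newcommand\diam{\operatorname{diam}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\op{o_{\mathrm p}}

\begin{document}
\title{The diameter of sparse random subgraphs\\ of commutative graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Keep each edge of a $d$-regular graph $G$ with probability $\la/d$, where $\la>1$ is constant. We determine the diameter and the typical distance in the resulting graph to within a factor $1+o(1)$, by formulae involving only the transition probabilities of simple random walk on $G$. We assume that small subsets of $G$ are sparse, and that $G$ has a commutativity property shared by all distance-transitive graphs, all abelian or conjugation-invariant Cayley graphs, and all Cartesian products of these. No global expansion or product structure is assumed, and the diameter need not be logarithmic. The main step is an approximate log-convexity inequality for random walk bridges.
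\end{abstract}

\section{Introduction and main results}

By the \emph{diameter} $\diam(H)$ of a graph $H$ we mean the largest finite distance between two of its vertices. Fix $\la>1$, let $\las<1$ solve $\las e^{-\las}=\la e^{-\la}$, and put $\kappa=\log(1/\las)$. Riordan and Wormald~\cite{RW} proved that
\begin{equation}\label{RW}
 \diam(G(n,\la/n))=\frac{\log n}{\log\la}+\frac{2\log n}{\kappa}+O_{\mathrm p}(1).
\end{equation}
Here the host graph is complete, so all pairs of vertices are alike. Our aim is to find what replaces \eqref{RW} when the host has a geometry of its own.

Let $G$ be a connected $d$-regular graph on $n$ vertices, and form $G_p$ by keeping the edges independently with probability $p=\la/d$. All limits are along a sequence of hosts with $n\to\infty$. We write \emph{whp} for `with probability tending to $1$', and $\op(1)$ for a term tending to $0$ in probability. Let $P$ be the transition matrix of simple random walk on $G$, so that $W=\la P$ is the matrix of edge probabilities. Define
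\[
 \tau(x,y)=\min\{t\ge0: W^t(x,y)\ge1\}.
\]
This is the first time at which a branching random walk from $x$ expects to have a particle at $y$.

We make two assumptions. We call $G$ \emph{commutative} if it is vertex-transitive and $P$ commutes with every $\Aut(G)$-invariant matrix. This holds if any two vertices are exchanged by an automorphism, since the invariant matrices then form an algebra of symmetric matrices. It holds for Cayley graphs whose generating set is closed under conjugation, and it is preserved by Cartesian products. Next, set
\[
 \ell=\lceil\log(d\log n)\rceil .
\]
We call $G$ \emph{locally sparse} if every set $U$ of at most $\exp(\ell^{30})$ vertices spans $o(d|U|)$ edges, uniformly in $U$. We have not tried to optimize the exponent $30$.

\begin{theorem}\label{main}
Let $\la>1$ be fixed, and let $G$ be connected, commutative and locally sparse. Then $\diam(G_p)=(1+\op(1))D$, where
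\begin{equation}\label{Ddef}
 D=\frac1\kappa\log\sum_{x,y\in V(G)}\las^{-\tau(x,y)} .
\end{equation}
Moreover, for some $C_0=C_0(\la)$, whp exactly one component of $G_p$ has at least $C_0\log n$ vertices.
\end{theorem}

\begin{theorem}\label{typ}
Under the same assumptions, let $x$ and $y$ be independent uniformly random vertices. Then whp the distance between $x$ and $y$ in $G_p$ is either infinite or $(1+o(1))\tau(x,y)$.
\end{theorem}

The theorems apply to the hypercube $Q^m$, to Hamming graphs over a fixed alphabet, to odd graphs and middle-layer graphs, to the Johnson graph $J(2m,m)$, and to the Cayley graph of $S_m$ generated by all transpositions. Indeed, in a product of graphs of maximum degree $\Delta$, a subgraph of minimum degree $k$ has at least $2^{k/\Delta}$ vertices: split it by a non-constant coordinate and keep the smallest part. This covers the first examples, as the middle-layer graph lies in a cube and doubly covers the odd graph. In the last two examples a subgraph of minimum degree $\delta d$ has $e^{\Omega(\delta m)}$ vertices, as one sees by taking $\delta m/10$ steps that use disjoint transpositions.

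In each case $D$ is explicit. For example, if $x,y\in Q^m$ differ in $k$ coordinates, then $W^t(x,y)$ is $(\la/m)^t\,t!$ times the coefficient of $u^t$ in $\sinh^ku\cosh^{m-k}u$. Here is a case in which the diameter is much larger than $\log n$. Let $I(v)=\frac{1+v}2\log(1+v)+\frac{1-v}2\log(1-v)$.

\begin{corollary}\label{torus}
Let $G$ be the torus $\mathbb Z_L^m$, where $L,m\to\infty$ and $\log\log L\le m^{1/31}$. Then $\diam(G_p)=(1+\op(1))mL/(2v)$, where $v=1$ if $\la\ge2$, and $v\in(0,1)$ solves $I(v)=\log\la$ if $\la<2$.
\end{corollary}

We now compare these results with earlier work. First-order forms of \eqref{RW} were obtained by Fernholz and Ramachandran~\cite{FR} for given degree sequences, and by Bollob\'as, Janson and Riordan~\cite{BJR} for finitely many vertex types. Near-critical $G(n,p)$ is treated in \cite{RW} and by Ding, Kim, Lubetzky and Peres~\cite{DKLP}. Much less is known for hosts with geometry. Bollob\'as, Kohayakawa and {\L}uczak~\cite{BKL} asked in 1994 for the order of the diameter of the giant component in $Q^m_p$. Erde, Kang and Krivelevich~\cite{EKK} proved the bound $O(m^3)$, and Diskin, Erde, Kang and Krivelevich~\cite{DEKK} the bound $O(m\log^2m)$. The correct order $\Theta(m)$ was found by Anastos, Diskin, Lichev and Zhukovskii~\cite{ADLZ}, who combined a second moment count of paths with the existence of many disjoint subcubes.

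The work closest to ours in method is that of Martinsson~\cite{Mar}, which builds on Fill and Pemantle~\cite{FP}. He studies first-passage percolation between two given vertices in a high Cartesian power of a fixed graph. He shows that the first moment bound is sharp exactly when no part of a certain bridge has positive expected excess, and verifies this for base graphs with the two kinds of symmetry mentioned above. The importance of the excess, and of commutativity, is thus due to him. In a Cartesian power the law of large numbers converts expected excess into typical excess. We have no such independence, and we must also control all pairs of vertices at once.

Formula \eqref{Ddef} has a simple interpretation. As in \cite{RW}, a vertex carries a pendant tree of height $j$ with probability about $\las^j$. If $x$ and $y$ are at distance about $\tau(x,y)$, then trees at $x$ and $y$ produce a distance $t$ with probability about $\las^{t-\tau(x,y)}$. These probabilities sum to $1$ when $t=D$. If $\tau$ is always $\log n/\log\la$, we recover the main terms of \eqref{RW}.

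The difficulty is to show that paths exist as soon as they are expected to. In Section~\ref{sec_bridge} we show that a bridge typically has no part with large excess. In Section~\ref{sec_meet} we deduce that either the second moment method succeeds, or the bridge can be cut in two at small cost. Induction on the length then gives the upper bound in Section~\ref{sec_up}. The lower bound is proved in Section~\ref{sec_low}.

\begin{remark}
Our results are of first order only, and we do not treat $\la\to1$. Local sparsity excludes the complete graph itself, but some such assumption is needed. In $K_m\square C_{m^2}$ each bundle of edges between consecutive cliques is absent with probability about $e^{-\la}$, so the diameter is $O(m\log m)$ whp, while $D\ge\lfloor m^2/2\rfloor$. Commutativity is used only in Section~\ref{sec_bridge}.
\end{remark}

\section{Preliminaries}

We assume throughout that $n$ is large. Note that $d$ and $\log n$ are at most $e^\ell$. Local sparsity forces $d\to\infty$ and $\log n>\ell^{30}$. Set
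\[
 M=\exp(\ell^{19}),\qquad r=\ell^{20},\qquad K=\ell^{25},\qquad t_0=\log n/\log\la,
\]
and write $\bar t=\max\{t,t_0\}$. Distances $\dist(x,y)$ and balls $B(z,j)$ refer to $G_p$, and $\dist_G$ is distance in $G$.

The rows of $W^s$ sum to $\la^s$, so for each $x$ only $O(\la^t)$ vertices $y$ have $\tau(x,y)\le t$. Hence at least half of all pairs have $\tau\ge t_0-O(1)$, and
\begin{equation}\label{Dlow}
 D\ge t_0+\frac{2\log n}\kappa-O(1),\qquad \sum_{x,y}\las^{-\bar\tau(x,y)}=O(\las^{-D}).
\end{equation}

\subsection{Neighbourhood growth}

\begin{lemma}\label{spec}
There is $\theta=\theta(n)\to0$ such that, for $s\le K$ and $|U|\le\exp(\ell^{20})$, the restriction of $P^s$ to $U\times U$ has operator norm at most $\theta^s$. In particular, $P^s(u,v)\le\theta^{\min\{s,K\}}$ for all $s$, $u$ and $v$.
\end{lemma}
\begin{proof}
Walks of length at most $K$ from $U$ stay in a set $U'$ of size at most $\exp(\ell^{27})$. Every subgraph of $G[U']$ has a vertex of degree at most $\eta d$, where $\eta\to0$, so $G[U']$ has an orientation with out-degrees at most $\eta d$. The matrix of this orientation has row sums at most $\eta d$ and column sums at most $d$, so its norm is at most $d\sqrt\eta$. Take $\theta=2\sqrt\eta$.
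\end{proof}

An \emph{exploration} is a sequence of sets $Z_0\subseteq Z_1\subseteq\cdots$. To find $Z_{j+1}$ we test, one at a time, the edges of $G$ from $Z_j\setminus Z_{j-1}$ to vertices not yet reached, and add the other end whenever a test succeeds. Each test must succeed with conditional probability between $(1+\la)/(2d)$ and $\la/d$. The next argument is standard.

\begin{lemma}\label{grow}
There is $c=c(\la)>0$ such that, for every $k$, with probability $1-O(e^{-ck})$ we have $(1+c)|Z_j|\le|Z_{j+1}|\le3\la|Z_j|$ whenever $k\le|Z_j|\le\exp(\ell^{20})$.
\end{lemma}
\begin{proof}
Let $m=|Z_j|$. When $Z_{j+1}$ is complete there have been $|Z_{j+1}|-|Z_0|$ successes. The number of tests is at most $dm$, and at least the number of edges from $Z_j$ to the complement of $Z_{j+1}$. If the upper bound fails, the first $dm$ tests include $2\la m$ successes. If the lower bound fails, then by local sparsity the first $(1-o(1))dm$ tests include fewer than $(1+c)m$ successes. For small $c$ both events have probability $e^{-\Omega(m)}$. Sum over $m\ge k$.
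\end{proof}

Let $C_0=3/c$ and $m_0=C_0\log n$, and call a component \emph{large} if it has at least $m_0$ vertices. Given a constant $C$, call $x$ \emph{$j$-deep} if there is a vertex $z$ with $\dist(z,x)=j$ and $|B(z,j)|\le C\log n$.

\begin{lemma}\label{deep}
For fixed $C$, a given vertex is $j$-deep with probability at most $n^{o(1)}\las^j$. The probability that two given vertices are $j$-deep and $j'$-deep, witnessed by disjoint balls, is at most $n^{o(1)}\las^{j+j'}$.
\end{lemma}
\begin{proof}
Let $T$ be a rooted tree of height $j$ with at most $C\log n$ vertices, $i$ of which have depth less than $j$. At most $|T|d^{|T|-1}/|\Aut T|$ copies of $T$ in $G$ have $x$ at depth $j$. If a copy is a breadth-first tree of $B(z,j)$, then its edges are present and, by local sparsity, at least $di-o(d\log n)$ specified edges are absent. So $T$ contributes at most $n^{o(1)}$ times $\la^{|T|-1}e^{-\la i}/|\Aut T|$. The latter is the probability that the first $j$ generations of a Poisson$(\la)$ Galton--Watson process form $T$.

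By \cite[Lemma 2.1]{RW}, generation $j$ of this process has size strictly between $0$ and $\omega$ with probability $O(\las^{\,j-\log\omega/\log\la})$. Taking $\omega=C\log n+1$ gives the first claim. For the second, sum in the same way over pairs of disjoint trees, applying local sparsity to their union.
\end{proof}

\subsection{Continuity in $\la$}

Our construction of paths needs a little room in $\la$. The next lemma provides it.

\begin{lemma}\label{cont}
For every $\delta>0$ the following holds for all small enough $\eps>0$. If $W^t(x,y)\ge e^{-\eps\bar t}$, then $W^s(x,y)\ge e^{\eps s}$ for some $1\le s\le(1+\delta)\bar t$.
\end{lemma}
\begin{proof}
Choose $\alpha$ small in terms of $\delta$ and $\la$, and $\eps$ much smaller than $\alpha$. Suppose first that
\begin{equation}\label{short}
 W^s(x,y)\ge e^{-2\alpha\bar t}\quad\text{for some }s\le\alpha\bar t.
\end{equation}
Let $u$ be the least even integer above $t_0+4\alpha\bar t/\log\la$. Since $P^u(y,y)\ge1/n$, we have $W^{s+u}(x,y)\ge e^{2\alpha\bar t}$, and we are done. So we assume that the conclusion fails, and derive \eqref{short}.

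If $t\le\alpha\bar t$, take $s=t$. Otherwise $t$ is large and, with $\eta=2\eps/\alpha$, we have $W^t(x,y)\ge e^{-\eta t}$ and $W^s(x,y)\le e^{\eta t}$ for $t\le s\le(1+\alpha)t$. Write $w_s(v)=W^s(v,y)$, and let $X$ be a uniformly random walk of length $t$ from $x$ to $y$. The expectation of $w_{t-j+k}(X_j)/w_{t-j}(X_j)$ is at most $W^{t+k}(x,y)/W^t(x,y)$. So, with probability at least $1/2$,
\begin{equation}\label{ratio}
 w_{t-j+k}(X_j)\le e^{3\eta t}w_{t-j}(X_j)\quad\text{for all }j\le t\text{ and }0\le k\le\alpha t.
\end{equation}

Let $J=\lceil3/\alpha\rceil$, $L=\lceil t/J\rceil$ and $\sigma=4\eta J$. Divide $[0,t]$ into intervals $[j_{i-1},j_i]$, $1\le i\le J$, of lengths $L_i\in\{L-1,L\}$. Put $T_i=t-j_{i-1}+L$ and $V_i=\sum_{s\le T_i}e^{-\sigma s}w_s$. Then
\[
 WV_i\le e^\sigma V_i+e^{-\sigma T_i}w_{T_i+1}.
\]
If \eqref{ratio} holds and $j\in[j_{i-1},j_i]$, then at $X_j$ the last term is at most $e^{3\eta t-\sigma L}V_i\le e^{-\eta t}V_i$. Hence $X_j$ lies in the set $U_i$ on which $V_i>0$ and $WV_i\le e^{2\sigma}V_i$. Let $B_i$ be $e^{-2\sigma}W$ restricted to $U_i\times U_i$. Schur's test with the vector $V_i$ gives $\|B_i\|\le1$, and we have shown that
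\[
 (B_1^{L_1}\cdots B_J^{L_J})(x,y)\ge\tfrac12e^{-\eta t-2\sigma t}\ge2e^{-3\sigma t}.
\]

We now use Carne's formula~\cite{Carne}: $z^k$ is the expectation of the Chebyshev polynomial of degree $|S_k|$ at $z$, where $S$ is simple random walk on $\mathbb Z$. Keeping only the terms with $|S_k|\le\alpha k$ gives a polynomial of degree at most $\alpha k$ whose coefficients have absolute sum at most $e^{\alpha k}$. On $[-1,1]$ it is bounded by $1$ and is within $2e^{-\alpha^2k/2}$ of $z^k$. Replace each $B_i^{L_i}$ by this polynomial in $B_i$. As $\sigma$ is small, the entry above changes by at most $e^{-3\sigma t}$. So some monomial in the $B_i$ of degree $s\le\alpha t$ has $(x,y)$ entry at least $e^{-3\sigma t-\alpha t}$. Since $0\le B_i\le W$ entrywise, \eqref{short} follows.
\end{proof}

One consequence is that for each $\delta>0$ there is $\eps'>0$ such that
\begin{equation}\label{early}
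 \sum_{s<\tau(x,y)/(1+\delta)}W^s(x,y)\le n^{-\eps'}\quad\text{whenever }\tau(x,y)>(1+\delta)t_0.
\end{equation}
Indeed, each term is less than $e^{-\eps\bar s}$.

\section{Random walk bridges}\label{sec_bridge}

Suppose that $t\ge1$ and $P^t(x,y)>0$. The \emph{bridge} of the triple $(x,y,t)$ is a uniformly random walk $X_0,\dots,X_t$ from $x$ to $y$. Its \emph{rate} $\rho=\rho(x,y,t)$ is defined by $P^t(x,y)=e^{-\rho t}$. The \emph{excess} of a time interval is
\[
 \xi[i,j]=\log P^{j-i}(X_i,X_j)+\rho(j-i).
\]
Thus $\xi[0,t]=0$, and $\Pr(X_s=u)$ is the value of $e^{\xi[0,s]+\xi[s,t]}$ when $X_s=u$. An interval with large excess forces a bottleneck elsewhere on the walk. We shall show that such intervals are rare.

We start with an inequality for arrays. To first order in $\beta$ it is subadditivity of entropy. What matters is that the error is cubic in $\beta$ rather than quadratic. Write $\langle\cdot\rangle$ for a uniform average.

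\begin{lemma}\label{array}
Let $f$ be a non-negative $d\times d$ array with $\langle f\rangle=1$, with row averages $a_i$ and column averages $b_j$. For $0<\beta\le1/\ell$,
\[
 \langle a^{1+\beta}\rangle\langle b^{1+\beta}\rangle\le e^{O(\beta^3\ell^4)}\langle f^{1+\beta}\rangle .
\]
\end{lemma}
\begin{proof}
Let $\E_0$ be expectation under the measure $a_ib_j/d^2$, and set $w=f/(ab)$. Then $w$ has conditional mean $1$ given either coordinate. We must compare $\E_0(a^\beta b^\beta)$ with $\langle f^{1+\beta}\rangle=\E_0(a^\beta b^\beta w^{1+\beta})$. Now
\[
 w^{1+\beta}\ge w+\beta w\log w\ge1+(1+\beta)(w-1)+\beta(\sqrt w-1)^2 .
\]
Let $Y=(a^\beta-1)(b^\beta-1)$. Functions of one coordinate are orthogonal to $w-1$, so the second expectation exceeds the first by at least
\begin{equation}\label{gap}
 \E_0\bigl((1+\beta)Y(w-1)+\beta a^\beta b^\beta(\sqrt w-1)^2\bigr).
\end{equation}
Since $a,b\le e^\ell$, we have $|Y|\le4$ and $Y^2\le8\beta^4(\log^4a+\log^4b)$. The set where $\min\{a,b\}<e^{-1/\beta}$ therefore contributes at least $-O(e^{-1/\beta})$ to \eqref{gap}. Elsewhere $a^\beta b^\beta\ge e^{-2}$, and completing the square in $\sqrt w-1$ shows that the integrand is at least $-O(Y^2(w+1)/\beta)$. Finally, $\E_0((w+1)\log^4a)=2\langle a\log^4a\rangle=O(\ell^4)$, and likewise for $b$. So \eqref{gap} is at least $-O(\beta^3\ell^4)$. As $\langle f^{1+\beta}\rangle\ge1$, the lemma follows.
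\end{proof}

Write $[F]$ for the matrix obtained by raising each entry of $F$ to the power $1+\beta$. Let $F\ge0$ be an invariant matrix; then $[F]$ is invariant too. Apply Lemma~\ref{array}, after scaling, to the array $F(u',v')$, where $u'$ and $v'$ range over the neighbours of $u$ and of $v$. The two factors on the left are the $(u,v)$ entries of $P[FP]$ and $[PF]P$, and these matrices are equal by commutativity. So, entry by entry,
\[
 \bigl(P[PF]\bigr)^2\le e^{O(\beta^3\ell^4)}\cdot P^2[F]\cdot[P^2F].
\]
Let $A_j$ be a fixed entry of $P^{k-j}[P^jF]$. Apply the last inequality to $P^{j-1}F$, take square roots, and multiply on the left by $P^{k-j-1}$. The Cauchy--Schwarz inequality gives $A_j^2\le e^{O(\beta^3\ell^4)}A_{j-1}A_{j+1}$. The $A_j$ are all positive or all zero, so
\begin{equation}\label{logcon}
 A_j\le e^{O(\beta^3\ell^4k^2)}A_0^{1-j/k}A_k^{j/k}\qquad(0\le j\le k).
\end{equation}

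\begin{lemma}\label{three}
Let $0\le s_0<s_1<s_2\le t$, and put $j=s_1-s_0$ and $k=s_2-s_0$. Given $q_0$ and $q_2$, let $q=(1-j/k)q_0+(j/k)q_2$. Then
\[
 \Pr\bigl(\xi[0,s_0]\le q_0,\ \xi[0,s_2]\le q_2,\ \xi[0,s_1]>q+\ell^3k^{2/3}\bigr)\le e^{-\ell^2/3}.
\]
\end{lemma}
\begin{proof}
Take $\beta=\ell^{-1}k^{-2/3}$ and $h=\ell^3k^{2/3}$. Obtain $F$ from $P^{s_0}$ by replacing entries larger than $e^{q_0-\rho s_0}$ by $0$. Let $\mathcal G$ be the event $\xi[0,s_0]\le q_0$, and let $Z=(FP^j)(x,X_{s_1})$. Taking $(x,u)$ entries in \eqref{logcon}, we have
\[
 \E\bigl(\mathbf 1_{\mathcal G}Z^\beta\mid X_{s_2}=u\bigr)=A_j/P^{s_2}(x,u).
\]
Also $A_0\le e^{\beta(q_0-\rho s_0)}P^{s_2}(x,u)$ and $A_k\le P^{s_2}(x,u)^{1+\beta}$. So when $\xi[0,s_2]\le q_2$, this conditional expectation is at most $e^{O(\ell)+\beta(q-\rho s_1)}$. By Markov's inequality, the probability that $\mathcal G$ holds, $\xi[0,s_2]\le q_2$ and $Z>e^{q-\rho s_1+h/2}$ is at most $e^{O(\ell)-\ell^2/2}$.

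On the other hand, $Z/P^{s_1}(x,X_{s_1})=\Pr(\mathcal G\mid X_{s_1})$. So the probability that $\mathcal G$ holds and this ratio is less than $e^{-h/2}$ is at most $e^{-h/2}$. The event in the lemma implies one of these two events.
\end{proof}

From now on write $\mu(s)=\min\{s,t-s\}$, where $t$ is the length of the bridge in question.

\begin{lemma}\label{excess}
An interval of length $0<s<t$ has excess greater than $8\ell^3\mu(s)^{2/3}$ with probability at most $\lceil\log_2(t/\mu(s))\rceil e^{-\ell^2/3}$.
\end{lemma}
\begin{proof}
For invariant $F$ the matrix $P^iFP^{t-s-i}$ does not depend on $i$, so neither does the law of $\xi[i,i+s]$. We may thus take $i=0$. Let $\mu_j=\min\{2^j\mu(s),t\}$. Apply Lemma~\ref{three} for decreasing $j$, to the times $(0,\mu_j,\mu_{j+1})$ if $s\le t/2$, and to $(t-\mu_{j+1},t-\mu_j,t)$ otherwise. Since $\xi[0,0]=\xi[0,t]=0$, outside the exceptional events we obtain
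\[
 \frac{\xi[0,s]}{\mu(s)}\le\sum_{j:\,\mu_j<t}\frac{\ell^3(2\mu_j)^{2/3}}{\mu_j}\le8\ell^3\mu(s)^{-1/3}.\qedhere
\]
\end{proof}

\section{Joining large sets}\label{sec_meet}

Call a triple $(x,y,t)$ of rate $\rho$ \emph{splittable} if there are a time $s$ and a vertex $u$ such that, with $g=\mu(s)/\log^2t$,
\begin{equation}\label{split}
 g\ge\ell^{22},\qquad P^s(x,u)\ge e^{-\rho s-g},\qquad P^{t-s}(u,y)\ge e^{-\rho(t-s)-g}.
\end{equation}

\begin{lemma}\label{long}
Every triple with $t\ge(\log n)^2/2$ is splittable.
\end{lemma}
\begin{proof}
Let $s=\lfloor t/2\rfloor$. As $X_s$ takes at most $n$ values, $\xi[0,s]+\xi[s,t]\ge-\log(2n)$ with probability at least $1/2$. By Lemma~\ref{excess}, whp both terms are at most $8\ell^3t^{2/3}$. So for some value $u$ of $X_s$ both are at least $-\log(2n)-8\ell^3t^{2/3}\ge-s/\log^2t$.
\end{proof}

Fix a small $\eps>0$. Let $p_1=e^{-\eps}p$, and define $p_2$ by $(1-p_1)(1-p_2)=1-p$, so that $p_2\ge\eps p/2$.

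\begin{lemma}\label{join}
Let $A$, $B$ and $U$ be sets of $\Theta(M)$ vertices, and let $1\le t\le(\log n)^2$. Suppose that for all $a\in A$ and $b\in B$ the triple $(a,b,t)$ has rate at most $\log\la-2\eps$ and is not splittable. Keep the edges meeting $U$ with probability $p_2$, and the others with probability $p_1$, independently. Then with probability at least $1-\exp(-M^{1/4})$ there is a path of length at most $t$ from $A$ to $B$.
\end{lemma}
\begin{proof}
We may assume that $A\cap B=\emptyset$. Choose $a\in A$ and $b\in B$ uniformly, and let $X$ be the bridge of $(a,b,t)$. Call $X$ \emph{tame} if, for every $s$, each interval of length $s$ has excess at most
\begin{equation}\label{tame}
 \ell^{18}+\mu(s)/\ell^4 .
\end{equation}
This exceeds $8\ell^3\mu(s)^{2/3}$, and $t\le e^{2\ell}$, so $X$ is tame whp by Lemma~\ref{excess}.

If $\mu(s)\ge K$ then, as the triple is not splittable, one of $\xi[0,s]$ and $\xi[s,t]$ is below $-\mu(s)/(4\ell^2)$. Bounding the other by \eqref{tame}, we see that for every $u$,
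\begin{equation}\label{spread}
 \Pr(X_s=u,\ X\text{ tame})\le\exp\bigl(-\mu(s)/(5\ell^2)\bigr).
\end{equation}
For $\ell^{18}\le s\le K$, Lemma~\ref{spec} gives instead
\[
 \Pr(X_s\in U,\ X\text{ tame})\le\frac1{|A|}\sum_{a\in A,\,u\in U}\la^sP^s(a,u)\,e^{2s}=O\bigl((e^2\la\theta)^s\bigr),
\]
and similarly at the other end. So whp $X$ is \emph{admissible}, meaning that it is tame and that $X_s\notin U$ whenever $\mu(s)\ge\ell^{18}$.

We use Janson's inequality in the following form. Suppose that edges are kept independently with probabilities $q_e$, and that $\gamma,\gamma'$ are independent non-empty edge sets with a common law $\nu$. Then the probability that no set in the support of $\nu$ is kept is at most $e^{-1/\Lambda}$, where
\[
 \Lambda=\E\Bigl(\mathbf 1_{\gamma\cap\gamma'\ne\emptyset}\prod_{e\in\gamma\cap\gamma'}q_e^{-1}\Bigr).
\]
This follows from \cite[Theorem 2.18(ii)]{JLR} by listing each $\gamma$ with multiplicity proportional to a rational approximation of $\nu(\gamma)\prod_{e\in\gamma}q_e^{-1}$.

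Let $\nu$ be the law of the loop-erasure of $X$, given that $X$ is admissible. Fix a path $\gamma$ of length at most $t$, with vertex set $V$, and let $k$ be the number of its edges used by $X$. An admissible walk has at most $2\ell^{18}$ edges meeting $U$. So it suffices to prove that
\begin{equation}\label{second}
 \E\bigl(p_1^{-k};\ k\ge1,\ X\text{ tame}\bigr)\le e^{O(\ell^{18})}M^{-1/2}.
\end{equation}

\emph{Mark} a step of $X$ if it traverses an edge of $\gamma$ for the first time. Let $\mu_*$ be the maximum of $\mu(s)$ over the times $s$ at which marked steps begin or end. By \eqref{spread} and the bound $p_1^{-1}\le e^\ell$, walks with
\begin{equation}\label{few}
 \mu_*\ge K\quad\text{and}\quad k\le\mu_*/(10\ell^3)
\end{equation}
contribute at most $t|V|\exp(-K/(10\ell^2))\le1/M$ to \eqref{second}. From now on we consider only tame walks for which \eqref{few} fails.

The marked steps fall into maximal \emph{runs}, each of which follows $\gamma$ in one direction. Before, between and after the runs are \emph{pieces}, of which only the first and last can have length $0$. If $t-2\mu_*\ge2$, then one piece contains $[\mu_*,t-\mu_*]$; call it the \emph{main} piece. Call any other piece \emph{short} if its length is at most $K$, and \emph{medium} otherwise. Let $f\le3\mu_*$ be the number of steps outside the main piece.

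Fix $a$, $b$, the runs and the lengths of the pieces. Each walk has probability $d^{-t}e^{\rho t}/(|A||B|)$. So the walks with these data contribute at most $1/(|A||B|)$ times a product of weights. A marked step has weight $e^\rho/(dp_1)\le e^{-\eps}$. A piece of length $s$ from $u$ to $v$ has weight $e^{\rho s}P^s(u,v)$, the exponential of its excess. We claim that this product is at most
\begin{equation}\label{weights}
 e^{\ell^{18}}e^{-\eps k/2}\prod_{\text{short}}(2\la)^sP^s(u,v)\prod_{\text{medium}}M^{-2}.
\end{equation}

By \eqref{tame}, the main piece has weight at most $\exp(\ell^{18}+f/\ell^4)$. If there is no medium piece, the factor $e^{f/\ell^4}$ is absorbed by the marked steps and the short pieces. If there is one, then $\mu_*\ge K$, so $k>\mu_*/(10\ell^3)$. A medium piece of length $s$ has weight at most $M^{-2}e^{2s/\ell^4}$, by \eqref{tame} and since $s>\ell^{25}$. The total factor to be absorbed is therefore at most $e^{3f/\ell^4}\le e^{90k/\ell}\le e^{\eps k/2}$. This proves \eqref{weights}.

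It remains to sum \eqref{weights}. The length of the main piece is determined by the other data. For distinct $u,v\in V$ let $R(u,v)=\exp(-\eps\dist_\gamma(u,v)/2)$, and let $R(u,u)=0$. Set
\[
 Q(u,v)=\sum_{s=1}^K(2\la)^sP^s(u,v)+tM^{-2}.
\]
As matrices on $V$, we have $\|R\|=O(1)$ and, by Lemma~\ref{spec}, $\|Q\|=o(1)$. Hence $\sum_{i\ge0}R(QR)^i$ has norm $O(1)$. Given the start of the first run and the end of the last, everything between them thus has total weight $O(|V|^2)$, whether or not it includes the main piece.

Now sum the weight of the first piece over its start in $A$ and its end in $V$. By Lemma~\ref{spec} the result is $O(\sqrt{M|V|})$ if this piece is not main, and it is $O(M|V|)$ if it is. The same holds for the last piece, and at most one of the two is main. So the sum of \eqref{weights} is at most $e^{O(\ell^{18})}M^{3/2}$. Dividing by $|A||B|=\Theta(M^2)$ gives \eqref{second}.
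\end{proof}

\section{The upper bound}\label{sec_up}

Fix a small $\delta>0$. Choose $\eps<\delta$ so that $\la e^{-4\eps}\ge(1+\la)/2$ and Lemma~\ref{cont} holds with $4\eps$ in place of $\eps$. Write $G_p=G_1\cup G_2$, where $G_1$ and $G_2$ are independent with edge probabilities $p_1$ and $p_2$. Call a vertex \emph{good} if its ball of radius $\ell^2$ in $G_1$ has at least $m_0$ vertices. For $z$ in a large component, let $j(z)$ be the largest $j$ with $|B(z,j)|<m_0$.

\begin{lemma}\label{dense}
Whp every vertex is within $G$-distance $r$ of a good vertex, and every $z$ in a large component is at distance $j(z)+1$ from a good vertex.
\end{lemma}
\begin{proof}
By Lemma~\ref{spec}, each ball of radius $r$ in $G$ has at least $\theta^{-r}$ vertices. Explore $G_1$ from $\lceil m_0\rceil$ of them. By Lemma~\ref{grow}, with probability $1-O(n^{-3})$ we reach $e^{\Omega(\ell^2)}$ vertices in $\ell^2$ steps, so some starting vertex is good.

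For the second claim, explore $G_p$ from $z$ until at least $m_0$ vertices have been reached, and then continue in $G_1$. The last layer found in $G_p$ has $e^{O(\ell)}$ vertices, so the same argument shows that one of them is good.
\end{proof}

\begin{lemma}\label{gooddist}
Whp all good $x$ and $y$ satisfy $\dist(x,y)\le(1+\delta)^2\bar\tau(x,y)$.
\end{lemma}
\begin{proof}
We first show that whp, for every triple $(x,y,t)$ with $x,y$ good and rate at most $\log\la-3\eps$, one of the following holds:
\begin{enumerate}
\item[(i)] $\dist(x,y)\le t+4r$;
\item[(ii)] there is a splittable triple $(a,b,t')$ with $\dist_G(x,a)\le r$, $\dist_G(y,b)\le r$, $t\le t'\le t+2r$ and $P^{t'}(a,b)\ge d^{-2r}P^t(x,y)$.
\end{enumerate}
By Lemma~\ref{spec} we have $t\ge K$, and by Lemma~\ref{long} we may assume that $t<(\log n)^2/2$.

Explore $G_1$ from $x$, stopping one step after the ball first has at least $M$ vertices. Whp the conclusion of Lemma~\ref{grow}, with $k=m_0$, holds for every starting vertex. If it does and $x$ is good, then we stop after $i\le r$ steps, and both the last layer $A$ and the set of earlier vertices have size $\Theta(M)$. Do the same from $y$, obtaining $i'$ and $B$. Let $U$ consist of the earlier vertices of both explorations, and put $t'=t+i+i'$.

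For $a\in A$ and $b\in B$ we have $P^{t'}(a,b)\ge d^{-2r}P^t(x,y)$, so $(a,b,t')$ has rate at most $\log\la-2\eps$. We have examined only edges of $G_1$ meeting $U$. If (ii) fails, apply Lemma~\ref{join}, using $G_2$ for the edges meeting $U$ and $G_1$ for the others. Then (i) holds with conditional probability at least $1-\exp(-M^{1/4})$. A union bound over $x$, $y$ and $t$ establishes the alternative.

Assume this alternative and the conclusion of Lemma~\ref{dense}. Let $\rho_0=\log\la-4\eps$ and $\Phi(t)=4t/\log t$. We prove by induction on $t\ge\ell$ that, for good $x$ and $y$,
\begin{equation}\label{ind}
 P^t(x,y)\ge e^{-\rho_0t-\Phi(t)}\quad\text{implies}\quad\dist(x,y)\le(1+\eps)t-\Phi(t).
\end{equation}
The rate is at most $\log\la-3\eps$, so $t\ge K$, and in case (i) we are done. In case (ii), take $s$, $u$ and $g$ as in \eqref{split} for $(a,b,t')$. For both $v=s$ and $v=t'-s$,
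\begin{equation}\label{Phi}
 \Phi(v)-\frac v{t'}\Phi(t')\ge\frac{4v(1-v/t')}{\log^2t'}\ge2g .
\end{equation}
Choose a good vertex $w$ within $G$-distance $r$ of $u$. Joining $x$ to $a$ and $u$ to $w$ by shortest paths in $G$, we find $t_1\in[s,s+2r]$ with
\[
 -\log P^{t_1}(x,w)\le\rho_0s+\frac s{t'}\Phi(t')+4r\ell+g\le\rho_0t_1+\Phi(t_1).
\]
In the same way we find $t_2\in[t'-s,t'-s+2r]$ for the pair $(w,y)$. Both lie in $[\ell,t)$, since $\mu(s)\ge g\ge\ell^{22}$. By induction and \eqref{Phi},
\[
 \dist(x,y)\le(1+\eps)(t+6r)-\Phi(t')-4g\le(1+\eps)t-\Phi(t),
\]
proving \eqref{ind}.

Finally, Lemma~\ref{cont} provides $1\le t\le(1+\delta)\bar\tau(x,y)$ with $P^t(x,y)\ge e^{-\rho_0t}$. Such a $t$ is at least $K$, so \eqref{ind} applies.
\end{proof}

Lemmas~\ref{dense} and~\ref{gooddist} show that whp there is exactly one large component. To bound the diameter, apply Lemma~\ref{deep} with $C=C_0$. Whp no vertex is $j$-deep for any $j>(1+\delta)\log n/\kappa$. By \eqref{Dlow}, all components that are not large then have diameter at most $D$.

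Let $z$ and $z'$ lie in the large component, and write $j=j(z)$ and $j'=j(z')$. If $B(z,j)$ meets $B(z',j')$, then $\dist(z,z')\le j+j'\le(1+\delta)D$. Otherwise, take good vertices $x$ and $y$ at distances $j+1$ from $z$ and $j'+1$ from $z'$. They have neighbours that are $j$-deep and $j'$-deep, witnessed by disjoint balls. By Lemma~\ref{deep} and \eqref{Dlow}, the expected number of such quadruples $(x,y,j,j')$ with $j+j'+\bar\tau(x,y)>(1+\delta)D$ is at most
\[
 n^{o(1)}\sum_{x,y}\las^{(1+\delta)D-\bar\tau(x,y)}\le n^{o(1)}\las^{\delta D}=o(1).
\]
So whp, for all such $z$ and $z'$,
\[
 \dist(z,z')\le j+j'+2+(1+\delta)^2\bar\tau(x,y)\le(1+\delta)^3D+2 .
\]
This is the upper bound in Theorem~\ref{main}.

\section{The lower bound}\label{sec_low}

Fix a small $\delta>0$. We first find a symmetric invariant set $\mathcal R$ of ordered pairs, an integer $h=\Omega(\log n)$ and a constant $\eps'>0$ such that
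\begin{equation}\label{Rh}
 h+\frac{\log|\mathcal R|}\kappa\ge(1-3\delta)D,\qquad\sum_{s\le h}W^s(x,y)\le n^{-\eps'}\ \text{ for }(x,y)\in\mathcal R .
\end{equation}
As $\tau\le D$, some set $\mathcal R_k=\{(x,y):\tau(x,y)=k\}$ has $k+\kappa^{-1}\log|\mathcal R_k|\ge(1-o(1))D$. If $k>(1+\delta)t_0$, take $\mathcal R=\mathcal R_k$, let $h$ be the largest integer below $k/(1+\delta)$, and use \eqref{early}. Otherwise take $h=\lfloor(1-\delta)t_0\rfloor$, and let $\mathcal R$ consist of the pairs for which the sum in \eqref{Rh} is at most $n^{-\delta/2}$; there are at least $n^2/2$ of these.

By transitivity each vertex is the first entry of $N=|\mathcal R|/n\ge1$ pairs. Set $a=\lfloor(1-\delta)\log|\mathcal R|/(2\kappa)\rfloor$, so that
\begin{equation}\label{many}
 |\mathcal R|\las^{2a}\ge n^\delta\max\{1,N\las^a\}.
\end{equation}
Let $\Delta$ be a large constant and $m=\lceil\Delta\log n/\kappa\rceil\ge m_0$. A \emph{tail} of $x$ is a component of $G_p-x$ that has at most $m$ vertices and contains a vertex at distance $a$ from $x$. Let $E_x$ be the event that $x$ has a tail and $|B(x,\ell^2)|>m$. If $E_x$ holds then $x$ is $a$-deep, so $\Pr(E_x)\le n^{o(1)}\las^a$.

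\begin{lemma}\label{tails}
For any $\zeta>0$, if $\Delta$ is large enough then $\Pr(E_x\cap E_y)\ge n^{-\zeta}\las^{2a}$ for all $x\ne y$.
\end{lemma}
\begin{proof}
We begin with the Poisson$(\la)$ Galton--Watson process. Consider the outcomes in which the root has exactly two children, a \emph{tail} child and a \emph{seed} child, behaving as follows.

The tail child starts a line of descent $u_1,\dots,u_a$ such that deleting the edges of this line splits its subtree into parts of at most $\Delta$ vertices. Let $q_\Delta$ be the probability that the process has total size at most $\Delta$. The expected number of such lines is $\la^{a-1}q_\Delta^a$, and there are never more than $\Delta a\le m$ of them. Also, $q_\Delta$ tends to the extinction probability $\las/\la$ as $\Delta\to\infty$.

The subtree of the seed child is examined generation by generation until it has more than $m$ vertices. We require this to happen within $\ell^2-1$ generations, with no examined vertex having more than $\Delta$ children. The process with offspring conditioned to be at most $\Delta$ is supercritical, so this has probability $\Omega(\Pr(\mathrm{Po}(\la)\le\Delta)^m)$.

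For large $\Delta$ we obtain a family $\mathcal T$ of partially examined trees, of size $O(\log n)$ and maximum degree at most $\Delta+1$, with total probability at least $n^{-\zeta/3}\las^a$.

Fix $T,T'\in\mathcal T$. Map their roots to $x$ and $y$, and map each child to a uniformly random neighbour of the image of its parent. We claim that this map $\phi$ is injective with probability $n^{-o(1)}$. To generate $\phi$, fix a vertex $o$ and give each tree edge an independent automorphism, uniform among those taking $o$ to a neighbour. Multiply these along the paths from the roots, starting with automorphisms taking $o$ to $x$ and to $y$, and apply the products to $o$.

Let $u,v$ be distinct vertices, not both roots, at distance $s$ in the tree obtained by identifying the roots. The event $\phi(u)=\phi(v)$ depends only on the $s$ edges between them, and has probability at most $\theta^{\min\{s,K\}}$. Call it \emph{short} if $s\le2K$, and in that case give it weight $\theta^{s/4}$. The short events involving a given edge have total weight at most some $\omega=o(1)$. Since $\theta^{s/2}\le\theta^{s/4}e^{-2\omega s}$, the Lov\'asz Local Lemma~\cite[Lemma 5.1.1 and its proof]{AS} applies: given that any set of other short events fail, each short event has probability at most its weight. So the event $\mathcal N$ that all short events fail has probability $n^{-o(1)}$.

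If $s>2K$, then one of $u$ and $v$ has its last $K$ ancestral edges on the path between them. Let $\mathcal N'$ be the event that all short events not involving these $K$ edges fail. Then $\Pr(\mathcal N)\ge e^{-2\omega K}\Pr(\mathcal N')$, while $\Pr(\phi(u)=\phi(v)\mid\mathcal N')\le\theta^K$. Hence $\Pr(\phi(u)=\phi(v)\mid\mathcal N)\le(2\theta)^K$. Summing over the $O(\log^2n)$ pairs proves the claim.

Suppose that $T$ and $T'$ have $e$ edges and $i$ examined vertices in total. By the claim, there are at least $n^{-o(1)}d^e/(|\Aut T||\Aut T'|)$ pairs of disjoint copies rooted at $x$ and $y$. Each pair is present, with no other edge at an examined vertex, with probability at least $p^e(1-p)^{di}$. The product of these two quantities is at least $n^{-o(1)}$ times the Galton--Watson probability of $(T,T')$. Each of these events implies $E_x\cap E_y$. At most four of them hold at once, since the copies are determined by $G_p$ and the choice of tail children. Summing over $T$ and $T'$ completes the proof.
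\end{proof}

Take $\zeta=\min\{\delta,\eps'\}/2$, and let $Y$ count the pairs $(x,y)\in\mathcal R$ for which $E_x\cap E_y$ holds. To show that $Y$ is concentrated we use Reimer's inequality~\cite{Rei}: the probability that two events are certified by disjoint sets of edges is at most the product of their probabilities.

We first note that if a vertex $w$ lies in a tail of $x$ and in a tail of $x'\ne x$, then one of these two tails contains the other root. Indeed, if $x'$ is not in the first tail, then there is a path from $w$ to $x$ avoiding $x'$. It follows that $w$ lies in tails of at most $2m+1$ vertices.

When $E_x$ holds, let $C_x$ be the union of the tails of $x$ and the ball of radius $\ell^2$ about $x$ in $G$. The states of the edges meeting $C_x$ certify $E_x$. Say that $x$ and $x'$ are \emph{related} if $C_x$ and $C_{x'}$ meet or are adjacent in $G$. Each $C_x$ has size $n^{o(1)}$, and each vertex lies in $n^{o(1)}$ of these sets. So each $x$ is related to only $n^{o(1)}$ vertices.

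Now consider two pairs $(x,y)$ and $(x',y')$ counted by $Y$. Those with no relation between $\{x,y\}$ and $\{x',y'\}$ contribute at most $(\E Y)^2$ to $\E Y^2$. Otherwise, by symmetry, suppose that $x'$ is related to $x$ or $y$. There are at most $n^{o(1)}Y$ such triples $(x,y,x')$. Either $y'$ is one of the $n^{o(1)}$ vertices related to the triple, or $E_{y'}$ is certified disjointly from it. Thus
\[
 \E Y^2\le(\E Y)^2+n^{o(1)}(1+N\las^a)\,\E Y=(1+o(1))(\E Y)^2,
\]
by \eqref{many} and Lemma~\ref{tails}. So whp $Y\ge\E Y/2$.

By \eqref{Rh}, every pair in $\mathcal R$ is at $G$-distance more than $\ell^2$. If $(x,y)$ is counted by $Y$, then $y$ cannot lie in a tail of $x$, as $B(y,\ell^2)$ would lie in that tail. The same holds with $x$ and $y$ exchanged, so the tails of $x$ and $y$ are disjoint, and any $x$--$y$ path avoids them. By Lemma~\ref{deep}, Reimer's inequality and \eqref{Rh}, the expected number of counted pairs with $\dist(x,y)\le h$ is at most
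\[
 n^{o(1)}|\mathcal R|\las^{2a}n^{-\eps'}=o(\E Y).
\]

Whp, therefore, some counted pair has $\dist(x,y)>h$. Both $x$ and $y$ lie in the unique large component, so their tails contain two vertices at finite distance greater than $h+2a\ge(1-5\delta)D$. This completes the proof of Theorem~\ref{main}.\qed

\section{Typical distances, and the torus}

\begin{proof}[Proof of Theorem~\ref{typ}]
Fix $\delta>0$. Since the rows of $W^s$ sum to $\la^s$, whp both $\tau(x,y)$ and $\dist(x,y)$ are at least $(1-\delta)t_0$. Together with \eqref{early}, this gives $\dist(x,y)\ge(1-2\delta)\tau(x,y)$ whp.

Whp $x$ and $y$ are not in a common component that is not large. If both are in the large component, then Lemma~\ref{grow} with $k=\ell$ shows that whp $j(x),j(y)=O(\ell)$. Lemma~\ref{dense} then gives good vertices $x'$ and $y'$ within distance $O(\ell)$ of $x$ and $y$. We have $W^t(x',y')\ge e^{-O(\ell^2)}$ for some $t=\tau(x,y)+O(\ell)$, so $\bar\tau(x',y')\le(1+2\delta)\bar\tau(x,y)$ by Lemma~\ref{cont}. Now apply Lemma~\ref{gooddist}.
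\end{proof}

\begin{proof}[Proof of Corollary~\ref{torus}]
Here $d=2m$ and $\ell^{30}=o(m)$, and a set $U$ spans $O(|U|\log|U|)$ edges, so Theorem~\ref{main} applies. Since $\log n=o(mL)$, we have $D=\max\tau+o(mL)$.

Let $x$ and $y$ be at $G$-distance $H=m\lfloor L/2\rfloor$. Lifting the walk to $\mathbb Z^m$ and applying the Chernoff bound in each orthant gives $P^t(x,y)\le2^me^{-tI(H/t)}$ for $t\ge H$. So $\tau(x,y)\ge(1-o(1))H/v$.

For the reverse bound, let $x,y$ be arbitrary, fix $0<v'<v$, and set $j=\lceil L/(2v')\rceil$. Allot $j$ or $j+1$ steps to each coordinate, according to the parity of its shortest displacement, and let $t$ be the total. The walk follows this allotment with probability $e^{-O(m\log L)}$. Given this, each coordinate has the required displacement with probability at least $e^{-jI(v')-O(\log L)}$. As $I(v')<\log\la$, we get $W^t(x,y)\ge1$. So $\max\tau\le(1+o(1))mL/(2v')$.
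\end{proof}

\end{document}
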